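# The critical exponent of maximal averages over smooth surfaces in ℝ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical Lebesgue exponent of the maximal averaging operator at every type A singularity of a smooth transversal surface in ℝ³. This was the last open case for transversal surfaces of finite type. As consequences we prove the effective multiplicity conjecture of Buschenhenke, Ikromov and Müller, and their geometric conjecture in dimension three. We also show that the Iosevich–Sawyer integrability conjecture fails in dimensions ten and higher.

## 1. Results

Let $S\subset\mathbb R^3$ be a smooth surface of finite type. Assume it is *transversal*: no affine tangent plane contains the origin. For $0\le a\in C_c^\infty(S)$ put
$$Mf(z)=\sup_{t>0}\Big|\int_S f(z-tz')\,a(z')\,d\sigma(z')\Big|.$$
The *critical exponent* $p_c$ at $x^0\in S$ is the infimum of those $p$ for which $M$ is bounded on $L^p$ whenever $a$ is supported sufficiently near $x^0$. After a linear change of variables, $x^0=(0,0,1)$ and $S$ is the graph of $1+\phi$, with $\phi(0)=0$ and $\nabla\phi(0)=0$. Let $\mathfrak h$ be Varchenko's height of $\phi$.

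### Previous results

If $\det D^2\phi(0)\ne0$, then $p_c=3/2$ (Stein, Greenleaf [St, Gr]). If $\mathfrak h\ge2$, then $p_c=\mathfrak h$ (Ikromov, Kempe and Müller [IKM]). If $\mathfrak h<2$ and $D^2\phi(0)=0$, then $p_c=\max\{3/2,\mathfrak h\}$ (Buschenhenke, Dendrinos, Ikromov and Müller [BDIM1]).

In the remaining case $\phi$ has a singularity of type $A_{n-1}$, with $3\le n<\infty$ and $\mathfrak h=2n/(n+2)$. The case $n=3$ is in [BDIM1]. For $n\ge4$, Buschenhenke, Ikromov and Müller [BIM] distinguish two subtypes, $A^-$ and $A^+$.

For $A^+$ they define an *effective multiplicity* $n_e>n/2$. Given a shear $x_1=u+\alpha(x_2)$ with $\alpha(0)=0$, let $(n_\alpha,1)$ be the point of height one on the boundary of the Newton polyhedron of
$$\phi(u+\alpha(x_2),x_2)-\phi(\alpha(x_2),x_2).\tag{1}$$
Then $n_e=\sup_\alpha n_\alpha$ and $p_e=2n_e/(n_e+1)$. Shears are taken analytic if $\phi$ is analytic, and smooth otherwise. For **analytic** $\phi$ they prove:

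- $p_c=\max\{3/2,\mathfrak h\}$ for subtype $A^-$;
- $p_c=\max\{3/2,p_e\}$ for subtype $A^+$, outside an exceptional class $A^e$;
- $\max\{3/2,p_e\}\le p_c\le\max\{3/2,2n/(n+1)\}$ on $A^e$.

They make two conjectures.

**Effective multiplicity conjecture.** $p_c=\max\{3/2,p_e\}$ for all of $A^+$.

**Geometric conjecture.** $p_c$ is the infimum of those $p$ for which, on some neighbourhood $\Omega$ of $0$,
$$\int_\Omega \sigma\big(S_\Omega\cap((z',Z(z'))+T)\big)^p\,dz'\le C|T|\tag{2}$$
for all symmetric convex bodies $T$. Here $S_\Omega$ is the part of $S$ over $\Omega$, and $Z$ ranges over graphs of small slope tangent to $S$ at $x^0$.

Both conjectures were verified for one model family in $A^e$ in [BDIM2], using FIO-cone multipliers. Those estimates were applied to mixed homogeneous surfaces in [BLMW], whose introduction describes the state of the problem.

### New results

Let $\phi$ be of type $A_{n-1}$, with $D^2\phi(0)=\operatorname{diag}(0,c)$ and $c\neq0$. Introduce local coordinates and the partial Legendre transform
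$$(x,y)=(x_1,\partial_2\phi(x_1,x_2)),\qquad \psi(x,y)=\phi(x_1,x_2)-x_2y .$$
Type $A_{n-1}$ means that $\psi(x,0)$ vanishes to order exactly $n$ at $0$. Let $X_0(y)$ solve $\partial_x^{n-1}\psi(X_0(y),y)=0$ with $X_0(0)=0$. For $1\le j\le n-2$, let $k_j\in\{1,2,\dots,\infty\}$ be the order of vanishing at $0$ of
$$a_j(y)=\partial_x^j\psi(X_0(y),y).$$
Define
$$\kappa=\max_{1\le j\le n-2}\frac{n-j}{k_j},\qquad m=\max\Big\{3,\ \frac n2,\ n-\kappa\Big\}.$$

**Theorem 1.** For every smooth $\phi$ of type $A_{n-1}$, $3\le n<\infty$,
$$p_c=\frac{2m}{m+1}.$$

**Corollary 2.** The effective multiplicity conjecture holds. The geometric conjecture holds for all smooth transversal surfaces of finite type in $\mathbb R^3$, and it suffices to test $Z=1$ and $Z=1+\phi$.

What is new is the whole exceptional class, and the removal of analyticity for all type A singularities. For example, $\phi=x_2^2+x_1x_2^3+x_1^7$ has $p_c=5/3$, whereas [BIM] gives $5/3\le p_c\le7/4$. We do not treat the endpoint $p=p_c$.

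Iosevich and Sawyer [IS] conjectured that, in any dimension and for $p>2$, $M$ is bounded on $L^p$ provided
$$\operatorname{dist}(\cdot,H)^{-1/p}\in L^1_{\rm loc}(S)\quad\text{for every affine hyperplane }H\not\ni0.\tag{3}$$
This is known for convex hypersurfaces of finite line type [IS] and for transversal surfaces of finite type in $\mathbb R^3$ [IKM]. The last section, which is independent of the others, proves the following.

**Theorem 3.** For every $d\ge10$ there is a transversal polynomial graph in $\mathbb R^d$ that satisfies (3) for all $p>2$, but whose maximal operator is unbounded on $L^p$ for some $p>2$.

### Method

We start from the idea behind Li's affine restriction theorem [Li], which builds on [LY]. Li approximates the surface by polynomials on small squares and decouples the level sets of the Hessian determinant into parallelograms. He stops at pieces, not necessarily flat, on which a classical estimate is sharp.

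We apply this to the *images of those level sets under the Gauss map*. We stop when the image is a parallelogram, and there interpolation between $L^1$ and $L^2$ is sharp.

To add up the pieces we use the cone square function estimate of Guth, Wang and Zhang [GWZ]. We bound the square function by a geometric mean of a good term and *the positive maximal operator itself*, which closes a bootstrap. A related interplay between positive and oscillatory estimates appears in the work of Gan, Oh and Shin on curves [GOS].

## 2. Lower bounds, and the proof of Corollary 2

We have $\psi_x=\partial_1\phi$ and $\psi_y=-x_2$. Also $\psi_{xx}(0)=\psi_{xy}(0)=0$, so $k_1\ge2$. The surface is parametrized by
$$\Gamma(x,y)=(x,\,-\psi_y,\,1+\psi-y\psi_y).$$
Fix a small square $U$ about $0$, near whose closure $|\psi_{yy}|\sim|\partial_x^n\psi|\sim1$ and $|\psi_x|,|y|\le1/10$. Taylor's formula gives
$$\psi_x(X_0(y)+u,y)=\sum_{j=1}^{n-2}\frac{a_j(y)}{(j-1)!}u^{j-1}+u^{n-1}W_0(u,y),\qquad |W_0|\sim1.\tag{4}$$

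Condition (2) is necessary [BIM]. Indeed, apply $M$ to $1_{2T}$, evaluate at $t(z',Z(z'))$ with $1\le t\le2$, and integrate in $(t,z')$. We test three bodies.

*Balls.* Small balls, with $Z=1+\phi$, give $p\ge3/2$.

*Slabs.* Take $Z=1$ and $T=[-1,1]^2\times[-Cw^n,Cw^n]$. Since $\phi=\psi(x,0)+O(y^2)$, we get $w^{(1+n/2)p}\lesssim w^n$. Thus $p\ge2n/(n+2)$.

*Planks.* Suppose $\kappa<n/2$. Fix $\kappa'\in(\kappa,n/2)$ and put $\nu=n-\kappa'$. On
$$B_w=\{|x-X_0(y)|\le w,\ |y|\le w^{\kappa'}\},$$
(4) gives $|\psi_x|\lesssim w^{n-1}$ and $|\psi_{xy}|\lesssim w^{\nu-1}+w^{n-2}$.

Start at a point satisfying the inequalities defining $B_w$ with the right sides halved. Displace $(x_1,x_2)$ by at most $(cw,cw^\nu)$. Since $dx_2=-\psi_{xy}dx-\psi_{yy}dy$, the coordinate $y$ changes by $O(w^\nu+w^{n-1})=o(\min\{w,w^{\kappa'}\})$. So the point stays in $B_w$, and
$$\phi\text{ changes by }O(w\cdot w^{n-1}+w^\nu w^{\kappa'})=O(w^n).\tag{5}$$
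Take $Z=1+\phi$, and let $T$ be the coordinate box with sides $w,w^\nu,Cw^n$. Then (2) yields
$$w^{1+\kappa'}w^{(1+\nu)p}\lesssim w^{1+\nu+n},$$
so $p\ge2\nu/(\nu+1)$. Let $\kappa'\downarrow\kappa$.

Together, the three tests show that (2) forces $p\ge2m/(m+1)$. This is the lower bound in Theorem 1.

**Proof of Corollary 2, assuming Theorem 1.** The three tests prove the geometric conjecture for type $A_{n-1}$. In all other cases $p_c=\max\{3/2,\mathfrak h\}$. This value is detected by balls and by slabs about the tangent plane, because the contact index equals $1/\mathfrak h$ [IKM].

For subtype $A^+$, the bound $p_c\ge\max\{3/2,p_e\}$ is in [BIM]. Since $n_e>n/2$, it remains to prove $n_e\ge n-\kappa$ when $\kappa<n/2$.

Write the curve $x=X_0(y)$ as $x_1=\alpha(x_2)$. Along it $|y|\sim|x_2|$. By (5), the function (1) is $O(w^n)$ for $|u|\le cw$ and $|x_2|\le cw^{\kappa'}$. Hence each of its Taylor monomials $u^jx_2^k$ satisfies $j+\kappa'k\ge n$. Thus $n_\alpha\ge n-\kappa'$, and we let $\kappa'\downarrow\kappa$. ∎

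## 3. A sublevel set lemma

The number $\kappa$ enters the upper bound only through the next lemma.

**Lemma 4.** Let $U$ be sufficiently small, let $l$ be an affine function, and let $J$ be an interval of length $\ell$. Suppose that for every $y\in J$ there is a horizontal segment $I_y\times\{y\}\subset U$ of length $w$ on which $|\psi_x(x,y)-l(y)|\le h$. Then
$$\ell\,w^{m-1}\lesssim h,$$
with a constant depending only on $\psi$.

**Proof.** Since $|\partial_x^n\psi|\sim1$, we have $w^{n-1}\lesssim h$. This settles the case $m=n$. We may therefore assume $n\ge4$ and $\kappa>0$.

Write $\sup_J|y|=\lambda^\kappa$. If $\lambda\le w$, then $\ell w^{m-1}\lesssim w^{\kappa+m-1}\le w^{n-1}$, and we are done. So assume $w<\lambda$. After shrinking $J$ by a factor at most four, $\lambda^\kappa/2\le|y|\le\lambda^\kappa$ on $J$. In particular $|a_j(y)|\lesssim\lambda^{n-j}$.

Put $u=x-X_0(y)$. If some $I_y$ lies in $\{|u|\ge C\lambda\}$ with $C$ large, then $|\psi_{xx}|\gtrsim\lambda^{n-2}$ there. Hence
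$$h\gtrsim w\lambda^{n-2}\ge w^{m-1}\lambda^{n-m}\gtrsim w^{m-1}\ell.$$

Otherwise all the $I_y$ lie in $\{|u|\le(C+1)\lambda\}$. Rescale by setting
$$G_\lambda(u,y)=\lambda^{1-n}\psi_x\big(X_0(\lambda^\kappa y)+\lambda u,\lambda^\kappa y\big),$$
$$w'=w/\lambda,\qquad \ell'=\ell/\lambda^\kappa,\qquad h'=h/\lambda^{n-1}.$$
As $\kappa+m\ge n$, it suffices to show $\ell'(w')^{m-1}\lesssim h'$. By (4), as $\lambda\to0$ the function $G_\lambda$ converges smoothly on compact sets to
$$G_0=c_nu^{n-1}+\sum_{j:\ \kappa k_j=n-j}c_ju^{j-1}y^{k_j},$$
where all displayed coefficients are nonzero. Since $U$ is small, $\lambda$ is small.

*Case 1: some $j\ge2$ occurs in the sum.* Let $N_0\ge1$ be the number of such $j$. We claim that for $y\ne0$ every root of $\partial_uG_0(\cdot,y)$ has multiplicity at most $m-2$.

The root $u=0$ has multiplicity at most $j-2\le n-\kappa-2$. The polynomial has $N_0+1$ monomials, so a nonzero root has multiplicity at most $N_0$. Let $q_0\ge\kappa$ be the least positive integer in $\kappa\mathbb Z$. The $N_0$ numbers $n-j$ are multiples of $q_0$ in $[2,n-2]$. There are three possibilities:

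- If $N_0=1$, then $N_0\le m-2$.
- If $q_0=1$, then $N_0\le n-3\le n-\kappa-2$.
- If $N_0,q_0\ge2$, then $n-\kappa-2\ge(N_0-1)q_0\ge N_0$.

This proves the claim. By compactness, $\sum_{1\le i\le m-1}|\partial_u^iG_\lambda|\gtrsim1$ on the relevant rectangle. Therefore $h'\gtrsim(w')^{m-1}$, which suffices.

*Case 2: $G_0=c_nu^N+c_1y^{k_1}$, where $N=n-1\ge3$.* Here $m-1\ge N-N/k_1\ge N/2$. Let $H$ be $G_\lambda$ minus any affine function of $y$. We claim that, on $|u|\le C+1$ and $1/2\le|y|\le1$,
$$|\{|H|\le h'\}|\lesssim (h')^{1/2+1/N}.\tag{6}$$

Fix the sign of $y$. If $|H_y|\gtrsim1$ throughout, (6) is clear. Otherwise we use that $|H_{yy}|\sim1$ and that $H_y$ is close to a function of $y$ alone. These facts give a critical point $y(u)$ in a slightly larger interval, and $y(u)$ is smoothly close to a constant. So $H_*(u)=H(u,y(u))$ satisfies $|H_*^{(N)}|\sim1$.

The section of the sublevel set at $u$ has length $\lesssim h'(h'+|H_*(u)|)^{-1/2}$. Also $|\{|H_*|\le t\}|\lesssim t^{1/N}$. Summing over dyadic $t\ge h'$ proves (6).

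Thus $\ell'w'\lesssim(h')^{1/2+1/N}$. Multiplying by $(w')^{N/2-1}\lesssim(h')^{1/2-1/N}$ gives $\ell'(w')^{N/2}\lesssim h'$. ∎

## 4. Two tools

### Algebraic functions

**Lemma 5.** Given boundedly many algebraic functions of bounded degree, there is a set $\mathcal Z\subset\mathbb C$ of bounded cardinality with the following property. On every disc disjoint from $\mathcal Z$, each branch $g$ is holomorphic. It either vanishes identically or satisfies $|g|\sim|g(z_0)|$ on the concentric disc of half the radius, where $z_0$ is the centre. The constants depend only on the degrees.

**Proof.** Let $\mathcal Z$ contain the branch points, poles and isolated zeros. A nonconstant branch takes each value at most $d=O(1)$ times. So a holomorphic $(d+1)$-st root of $g/g(z_0)$ omits $0$ and some $(d+1)$-st root of unity. Schottky's theorem bounds it on the smaller disc. The same argument applies to $g(z_0)/g$. ∎

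We combine this with a Whitney partition of unity relative to $\mathcal Z$, stopped at a scale $\lambda$. On a bounded real interval it has $O(1)$ *exceptional* intervals of length $\sim\lambda$. It also has $O(\log(1/\lambda))$ *regular* intervals $I$, with $|I|\gtrsim\lambda$ and $\operatorname{dist}(I,\mathcal Z)\ge100|I|$.

### Summing over a cone

Write frequencies as $\xi=\tau(-s,-r,1)$. Let $r_V\in[-C,C]$ be $\ell$-separated, and let $u_V$ have Fourier support in
$$\{\tau\sim1,\ |r-r_V|\lesssim\ell,\ |s-r^2|\lesssim\ell^2\}.$$
Then
$$\Big\|\sum u_V\Big\|_q\lesssim_\varepsilon\ell^{-\varepsilon}\Big\|\Big(\sum|u_V|^2\Big)^{1/2}\Big\|_q,\qquad2\le q\le4.\tag{7}$$
For $q=4$ this is the theorem of [GWZ], after a linear change of variables.

We recall the standard passage to smaller $q$. Let $\Phi_V$ be smooth reproducing kernels for these planks. Interpolate the map $(u_V)\mapsto\sum\Phi_V*u_V$ between $L^2(\ell^2)$ and $L^4(\ell^2)$. The $L^4$ bound needs, besides [GWZ], an $L^2$ bound for $f\mapsto\sup_V|\Phi_V|*|f|$. We can majorize $|\Phi_V|$ by a positive kernel with Fourier transform $C\prod_{i=1}^3e^{-|\xi\cdot E_i(r_V)|}$, where the vectors $E_i(r)$ are polynomial in $r$. This has bounded variation in $r$, uniformly in $\xi$. The Rademacher–Menshov argument then gives the bound $O(\log(2/\ell))$.

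**Lemma 6.** Let $3/2\le p\le2$, $q=p'$ and $\theta=p/2$. Suppose $|g''|\sim1$ and $|g'''|\lesssim1$ on $[-10,10]$. Let $P$ range over boundedly overlapping intervals of length $\ell\le1$ with centres in $[-2,2]$. Let $u_P$ have Fourier support in
$$\{\tau\sim1,\ r\in4P,\ |s-g(r)|\lesssim\ell^2\}.$$
Then, for every integer $k\ge1$,
$$\Big\|\sum u_P\Big\|_q\lesssim_{k,\varepsilon}\ell^{-(2/3)^k-\varepsilon}\Big\|\sum|u_P|\Big\|_q^{1-\theta^k}\Big(\sum\|u_P\|_q^q\Big)^{\theta^k/q}.$$

**Proof.** We use the iteration of Pramanik and Seeger [PS]. Choose dyadic numbers $\ell_j\sim\ell^{(2/3)^{k-j}}$ for $0\le j\le k$. For a dyadic interval $V$, let $u_V$ and $G_V$ be the sums of $u_P$ and of $|u_P|$ over those $P$ with centre in $V$. Put
$$G=\sum_P|u_P|,\qquad D_j=\Big(\sum_{|V|=\ell_j}\|u_V\|_q^q\Big)^{1/q}.$$

Near an interval $V$ of length $\ell_j$, the function $g$ is within $O(\ell_j^3)=O(\ell_{j+1}^2)$ of a nondegenerate quadratic polynomial. So (7) applies to the subintervals $V'\subset V$ of length $\ell_{j+1}$. Since $\frac12=(1-\theta)+\frac\theta q$, Hölder's inequality gives
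$$\|u_V\|_q\lesssim\ell^{-\varepsilon}\|G_V\|_q^{1-\theta}\Big(\sum_{V'\subset V}\|u_{V'}\|_q^q\Big)^{\theta/q}.$$
Sum the $q$-th powers, using Hölder again and $\sum_VG_V^q\le G^q$. This gives
$$D_j\lesssim\ell^{-\varepsilon}\|G\|_q^{1-\theta}D_{j+1}^\theta.$$
Iterate, starting from $\|\sum u_P\|_q\lesssim\ell_0^{-1}D_0$. ∎

## 5. The estimate at one frequency

In this section $p=2m/(m+1)\in[3/2,2)$ and $q=p'$. Let $\chi$ be a smooth even bump, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\beta(t)=\chi(t)-\chi(2t)$ and $\zeta=\beta1_{(0,\infty)}$.

For an amplitude $b$ on $U$, let $\mu^b$ be the pushforward of $b\,dx\,dy$ under $\Gamma$. For dyadic $R\ge2$ define $K_R^b$ by
$$\widehat{K_R^b}(\xi)=\zeta(\tau/R)\chi(s)\chi(r)\,\widehat{\mu^b}(\xi).$$
For real $a\in C_c^\infty(U)$, nonstationary phase shows that
$$\mu^a=(\text{a Schwartz function})+\sum_R2\operatorname{Re}K_R^a.\tag{8}$$
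Write $K_t=t^{-3}K(\cdot/t)$. Let $N_p(K)$ be the $L^p$ operator norm of $f\mapsto\sup_{1\le t\le2}|f*K_t|$.

**Proposition 7.** $N_p(K_R^a)\lesssim_{a,\varepsilon}R^\varepsilon$ for every $\varepsilon>0$.

### 5.1. Setting up the bootstrap

Let $e$ be the infimum of all $e'\ge0$ such that $N_p(K_R^a)\lesssim_aR^{e'}$ for every $a\in C_c^\infty(U)$. It is finite, by (11) below. We must show that $e=0$.

Let $S_\lambda$ be the $\lambda$-neighbourhood of the image under $\Gamma$ of a fixed compact subset of $U$. Then
$$N_p(\lambda^{-1}1_{S_\lambda})\lesssim_\varepsilon\lambda^{-e-\varepsilon}.\tag{9}$$
To see this, choose $a\ge0$ equal to one near the compact set. Choose a Schwartz function $\vartheta\ge0$, positive on a large ball, with compact Fourier support. For $1\le t\le2$ we have $(\lambda^{-1}1_{S_\lambda})_t\lesssim\mu^a_t*\vartheta_\lambda$. Only the terms of (8) with $R\lesssim1/\lambda$ survive this convolution, and (9) follows.

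Fix $a$, a small $\varepsilon>0$, and a large $R$. Put
$$\delta=R^{-1/2},\qquad\Lambda=R^\varepsilon,\qquad\eta=\Lambda\delta.$$
Implicit constants may depend on $\varepsilon$, but the exponents $C$ in $\Lambda^C$ do not. A kernel is *negligible* if it is $O(R^{-N}(1+|z|)^{-4})$ for all $N$.

We will repeatedly use the following estimate. Suppose
$$\widehat{K_P}=\zeta(\tau/R)\,\omega_P(s,r)\,\widehat{\mu^{b_P}},$$
where the $\omega_P$ are bumps adapted to boundedly overlapping parallelograms in a bounded set. Suppose that $\|b_P\|_1\lesssim A$, and that $|\widehat{\mu^{b_P}}|+|\nabla\widehat{\mu^{b_P}}|\lesssim d$ on the support of the cutoff. Then
$$\Big\|\sup_{1\le t\le2}\Big|\sum_Pf_P*K_{P,t}\Big|\Big\|_p\lesssim B\Big(\sum_P\|f_P\|_p^p\Big)^{1/p},\qquad B^m=\delta^{-m-1}A\,d^{m-1}.\tag{10}$$

Indeed, for fixed $t$ the norm from $L^1(\ell^1)$ to $L^1$ is $O(A)$, and the norm from $L^2(\ell^2)$ to $L^2$ is $O(d)$. The same holds for $R^{-1}\partial_tK_{P,t}$, because $\omega_P$ is homogeneous of degree zero in $\xi$. Interpolation and Sobolev embedding in $t$ give $B=R^{1/p}A^{2/p-1}d^{2-2/p}$, which is (10).

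Taking $d=A$ gives
$$N_p(K_R^b)\lesssim R^{1/p}\|b\|_1.\tag{11}$$
So an amplitude of mass $O(\delta^{3/2})$ contributes $O(1)$.

All bounds on $\widehat{\mu^b}$ below remain valid when $b$ is multiplied by a fixed smooth function. They therefore also hold for the derivatives of $\widehat{\mu^b}$.

### 5.2. Decomposition by the size of the curvature

Split $a$ smoothly into $O(\Lambda^4)$ pieces $a_Q$, supported on squares $Q$ of side $\Lambda^{-2}$. Fix $Q$, with centre $(x_Q,y_Q)$. Let $\Psi$ be the Taylor polynomial of $\psi$ at the centre, of degree so large in terms of $\varepsilon$ and $n$ that
$$|\partial^\alpha(\psi-\Psi)|\lesssim_\alpha R^{-10}\Lambda^{2|\alpha|}\tag{12}$$
on every fixed dilate of $Q$. All points $(x,y)$ used below lie in such a dilate.

The Gaussian curvature is comparable in size to $\psi_{xx}$. Factor its polynomial approximation as
$$F(x,y):=\Psi_{xx}(x,y)=F_0(x)\prod_{k\ge1}(y-y_k(x)).$$
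Add the auxiliary function $y_0\equiv y_Q$, which is not included in the product. Put $Y_i=\operatorname{Re}y_i$. Locally each $Y_i$ has the form $(y_i+y_j)/2$, so it is algebraic of bounded degree.

Apply Lemma 5 to $F_0$ and to all possible functions $Y_i'$, $Y_i-Y_k$ and $Y_i-y_k$. Take a Whitney partition $\{\chi_I\}$ in $x$, stopped at scale $\delta^{3/2}$. The exceptional intervals are handled by (11).

Fix a regular interval $I$, with centre $x_I$ and length $L\lesssim\Lambda^{-2}$. Each of the listed functions has essentially constant modulus on the complex disc of radius $20L$ about $x_I$. In particular, each $Y_i$ is constant or strictly monotone on $10I$. Put
$$\gamma_i=|Y_i'(x_I)|,\qquad\sigma_i(v)=|F_0(x_I)|\prod_{k\ge1}\big(v+|Y_i(x_I)-y_k(x_I)|\big).$$
For $x\in10I$, the triangle inequality gives
$$|F(x,y)|\lesssim\sigma_i(|y-Y_i(x)|).\tag{13}$$
The two sides of (13) are comparable if $|y-Y_i(x)|\lesssim\min_k|y-Y_k(x)|$, because $|y-y_k|\ge|y-Y_k|$.

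Decompose $a_Q\chi_I$ into the *core*
$$a_Q\chi_I\Big(1-\prod_i\Big[1-\chi\Big(\frac{y-Y_i(x)}\eta\Big)\Big]\Big)$$
and the *layers*
$$a_Q\chi_I\prod_i\beta\Big(\frac{y-Y_i(x)}{v_i}\Big),\qquad v_i\in\{2\eta,4\eta,\dots\}.$$
For each $i$ only $O(\log R)$ values of $v_i$ occur, since $|Y_i-y_Q|$ is essentially constant. So there are $O(\Lambda^C)$ cores and layers in total.

All these amplitudes satisfy $|\partial_y^kb|\lesssim\eta^{-k}$. The phase is $\xi\cdot\Gamma=\tau(1+\Theta)$, where
$$\Theta=\psi(x,y)+(r-y)\psi_y(x,y)-sx,\qquad\Theta_y=(r-y)\psi_{yy}.$$
Let $\tau\sim R$, and fix a small $c>0$. On $|y-r|\ge c\eta$, each integration by parts in $y$ gains $\Lambda^{-2}$. On the remaining region,
$$\Theta=\psi(x,r)-sx+(y-r)^2W(x,y,r)\tag{14}$$
with $W$ smooth. Hence
$$|\widehat{\mu^b}(\xi)|\lesssim\eta\sup_{|y-r|\le2c\eta}\Big|\int e^{-i\tau(\psi(x,r)-sx)}\,\tilde b(x,y)\,dx\Big|+O(R^{-N}),\tag{15}$$
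where $\tilde b=b\,e^{-i\tau(y-r)^2W}$. The $j$-th $x$-derivative of this exponential factor is $O(\Lambda^{2j})=O(L^{-j})$. Since the $Y_i$ are monotone, $\tilde b$ has bounded variation in $x$.

### 5.3. The core

Only indices with $|Y_i-y_Q|\lesssim\Lambda^{-2}$ matter here. For each of them, let $\rho_i$ be the largest number in $(0,L]$ such that
$$\gamma_i\rho_i\le\eta,\qquad\sigma_i(\gamma_i\rho_i)\rho_i^2\le\delta^2.$$
Put $\rho=\max_i\rho_i$.

*The integral in (15) is $O(\rho)$.* Split $I$ into $O(1)$ intervals according to which $Y_i(x)$ is nearest to $r$. On the support of the integrand the nearest one is within $3\eta$ of $r$. So the part belonging to $i$ has length $\lesssim\min\{L,\eta/\gamma_i\}$. This suffices unless $\sigma_i(\gamma_i\rho_i)=\delta^2/\rho_i^2$.

In that case, the set where $|r-Y_i(x)|<\gamma_i\rho_i$ has length $O(\rho_i)$. On the remaining $O(1)$ intervals, (12) and (13) give $|\psi_{xx}(x,r)|\gtrsim\delta^2/\rho_i^2$. Van der Corput's lemma then gives $O(\rho_i)$.

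*We have $\rho^3L^{n-3}\lesssim\delta^2$.* Choose $i$ with $\rho_i=\rho$, and write $Y=Y_i$, $\gamma=\gamma_i$, $\bar y=Y(x_I)$. By (13), $|F|\lesssim\delta^2/\rho^2$ where $|y-Y(x)|\le\gamma\rho$. Markov's inequality for polynomials gives
$$\gamma\rho\,|F_y(x,Y(x))|\lesssim\delta^2/\rho^2.$$
For $x\in I$ we have $|\bar y-Y(x)|\lesssim\gamma L\le\eta L/\rho$, and $F_{yy}=O(1)$. Taylor's formula in $y$ therefore gives
$$|\psi_{xx}(x,\bar y)|\lesssim\frac{\delta^2L}{\rho^3}+\frac{\eta^2L^2}{\rho^2}\lesssim\frac{\delta^2L}{\rho^3}.$$
The supremum of the left side over $I$ is $\gtrsim L^{n-2}$, because $|\partial_x^n\psi|\sim1$. The assertion follows.

Now apply (10) with a single piece, $A=L\eta$ and $d=\eta\rho$. This gives $B^m=\Lambda^m\delta^{-1}L\rho^{m-1}$. Since $2m\ge\max\{5,n\}$,
$$L^2\rho^{2m-2}\le\rho^3L^{2m-3}\le\rho^3L^{n-3}\lesssim\delta^2.$$
So the core contributes $O(\Lambda)$.

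### 5.4. A layer and its Gauss image

Let $b$ be a nonzero layer, and choose $i$ with $v_i$ minimal. Write $v=v_i$, $Y=Y_i$, $\gamma=\gamma_i$ and $\sigma=\sigma_i(v)$. Then $v\le v_0\lesssim\Lambda^{-2}$. On the support of $b$ we have $|F|\sim\sigma$, so $\sigma\lesssim1$. Define
$$w=\min\{L,v/\gamma\},\qquad\rho=\min\{w,\delta\sigma^{-1/2}\},\qquad\bar\sigma=\delta^2/\rho^2,\qquad h=\Lambda\bar\sigma w.$$

Horizontal sections of $\operatorname{supp}b$ have diameter $O(w)$. By (11) we may assume $w\ge\delta^{3/2}$. Then $\eta^2\lesssim h\ll1$.

Since $|Y_k-Y|\lesssim v_k$, Cauchy's estimates give $|Y_k^{(j)}|\lesssim v_kw^{-j}$ for $j\ge1$. Hence $|\partial_x^jb|\lesssim w^{-j}$.

Let $\mathcal S=\{x\in5I,\ |y-Y(x)|\le Cv\}$, with $C$ a sufficiently large constant. By (12), (13) and Markov's inequality on rectangles of size $w\times v$,
$$|\partial_x^j\psi|\lesssim\bar\sigma w^{2-j}\quad(j\ge2),\qquad|\psi_{xxy}|\lesssim\bar\sigma/\eta\qquad\text{on }\mathcal S.\tag{16}$$

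Put $J=Y(I)+[-2v,2v]$, and let $J^+$ be its $c|J|$-neighbourhood. If $\gamma L/v$ exceeds a large constant, then $J^+\subset Y(3I)$, and we put $X=Y^{-1}$ on $J^+$. Otherwise $w\sim L$, and we put $X\equiv x_I$.

In both cases, for $y\in J^+$, the horizontal section of $\mathcal S$ is an interval of length $O(w)$ containing $[X(y)-w,X(y)+w]$. The function $g(y)=\Psi_x(X(y),y)$ is algebraic of bounded degree, and (16) gives
$$\psi_x(x,y)=g(y)+O(h)\qquad\text{for }(x,y)\in\mathcal S,\ y\in J^+.\tag{17}$$
Thus the gradient $\nabla\phi=(\psi_x,y)$ maps the layer into an $O(h)$-neighbourhood of the curve $s=g(r)$.

Apply (17) at $(x,r)$ and expand in $r$. Since $\eta^2\lesssim h$,
$$g(r)=\psi_x(x,y)+(r-y)\psi_{xy}(x,y)+O(h)\qquad\text{for }|r-y|\lesssim\eta.\tag{18}$$
This holds for $r,y\in J^+$ whenever $(x,y)\in\operatorname{supp}b$ or $x=X(y)$.

Apply Lemma 5 to $g''$. Take a Whitney partition of $J$ stopped at scale $\sim\eta$, using intervals $J'$ short enough that $10J'\subset J^+$.

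On a regular interval we have $|g''|\sim k'$ for some $k'\ge0$, and $|g'''|\lesssim k'/|J'|$. By (18), $k'\eta^2\lesssim h$. Subdivide $J'$ by a smooth partition of unity into boundedly overlapping intervals $P$ of length
$$\ell\sim\min\{|J'|,(h/k')^{1/2}\}\gtrsim\eta.$$
An exceptional interval is kept as a single piece $P$, with $\ell\sim\eta$.

We obtain $O(\log R)$ families of pieces. Fix one family, and denote its amplitudes by $b_P$. For each $P$ there is an affine function $l_P(r)=\alpha_P+\beta_Pr$ with $g=l_P+O(h)$ on $4P$. By (17) and (18),
$$|\psi_x-l_P(y)|\lesssim h,\qquad|\psi_{xy}-\beta_P|\lesssim h/\eta\qquad\text{on }\operatorname{supp}b_P.\tag{19}$$

### 5.5. Three properties of the pieces

**(a) Frequency localization.** By (15), $\widehat{\mu^{b_P}}=O(R^{-N})$ unless $r\in2P$.

Suppose $r\in2P$ and $|s-l_P(r)|\ge Ch$. Then $|\psi_x(x,r)-s|\ge h$ on the support of the integrand in (15). Rescale $x$ by $w$, and put $D=R\bar\sigma w^2\ge1$. The phase then has first derivative $\gtrsim\Lambda D$, and its higher derivatives are $O(D)$ by (16). Integration by parts again gives $O(R^{-N})$.

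Up to a negligible kernel, we may therefore replace $K_R^{b_P}$ by $K_P=\Phi_P*\mu^{b_P}$, where
$$\widehat{\Phi_P}=\zeta(\tau/R)\,\chi\Big(\frac{r-r_P}\ell\Big)\,\chi\Big(\frac{s-l_P(r)}{Ch}\Big)$$
and $r_P$ is the centre of $P$.

**(b) Estimate (10) holds with $B\lesssim\Lambda$.** The mass of $b_P$ is $O(w\ell)$. On the support of the integrand in (15) we have $|r-Y_k(x)|\sim v_k$ for all $k$, so $|F(x,r)|\sim\sigma$. The trivial bound and van der Corput's lemma allow us to take $d=\eta\rho$. Hence
$$B^m=\Lambda^{m-1}\delta^{-2}\,w\ell\rho^{m-1}.$$
By (17), Lemma 4 applies to the segments $|x-X(y)|\le w$, $y\in P$. It gives $\ell w^{m-1}\lesssim h=\Lambda\delta^2w/\rho^2$. Since $m\ge3$ and $\rho\le w$,
$$w\ell\rho^{m-1}\le\ell w^{m-2}\rho^2\lesssim\Lambda\delta^2.$$
Thus $B\lesssim\Lambda$.

**(c) A positive majorant.** We claim that
$$\sum_P|K_P|\lesssim\Lambda^2R\,1_{S_{C\Lambda/R}}+\text{a negligible kernel}.\tag{20}$$

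The function $\widehat{\Phi_P}$ is a fixed bump function of the three numbers $\xi\cdot E_i$, where
$$E_1=\frac{(1,-\beta_P,\alpha_P)}{Rh},\qquad E_2=\frac{(0,1,r_P)}{R\ell},\qquad E_3=\frac{(0,0,1)}R.$$
These vectors have length $O(1)$, by (19). Thus
$$\Big|\Phi_P\Big(\sum c_iE_i\Big)\Big|\lesssim_NR^3h\ell\,(1+|c|)^{-N}.$$
Up to a negligible kernel we may restrict $\Phi_P$ to $T_P=\{\sum c_iE_i:|c_i|\le\Lambda\}$. The horizontal projection of $T_P$ has area $O(\Lambda^2/(R^2h\ell))$. So the resulting part of $K_P$ is bounded by $O(\Lambda^2R)$.

It remains to locate its support. Let $z=\Gamma(x,y)+\sum c_iE_i$, with $(x,y)\in\operatorname{supp}b_P$ and $|c_i|\le\Lambda$. Put $\Delta=c_1/(Rh)$ and $x'=x+\Delta$. Then $|\Delta|\le\rho^2/w\le\rho$. By (16) and (19),
$$z_2+\psi_y(x',y)=(\psi_{xy}(x,y)-\beta_P)\Delta+\frac{c_2}{R\ell}+O\Big(\frac{\bar\sigma\Delta^2}\eta\Big)=O\Big(\frac{\Lambda}{R\eta}\Big)=O(\delta).$$
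As $|\psi_{yy}|\sim1$, the point $z$ lies on the vertical line through $\Gamma(x',y')$ for some $y'=y+O(\delta)$. In particular $y'\in2P$.

Now measure heights above the tangent plane at $\Gamma(x,y)$. By (14) and (16), the height of $\Gamma(x',y')$ is
$$\psi(x',y)-\psi(x,y)-\psi_x(x,y)\Delta+O(|y'-y|^2)=O(\bar\sigma\rho^2+\delta^2)=O(1/R).$$
By (19), the height of $z$ is
$$c_1\frac{l_P(y)-\psi_x(x,y)}{Rh}+c_2\frac{r_P-y}{R\ell}+\frac{c_3}R=O(\Lambda/R).$$
So $z\in S_{C\Lambda/R}$. Finally, $y'$ is determined by $z$ and the intervals $2P$ overlap boundedly. Only $O(1)$ pieces therefore contribute at $z$, which proves (20).

### 5.6. Closing the bootstrap

Linearize the supremum by a measurable function $t(z)\in[1,2]$. For $\|f\|_q=1$, put
$$u_P(z')=\int K_{P,t(z)}(z-z')f(z)\,dz.$$
By duality, it suffices to estimate $\|\sum_Pu_P\|_q$. The dual form of (b) gives
$$\Big(\sum_P\|u_P\|_q^q\Big)^{1/q}\lesssim\Lambda.$$
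Property (c) and (9) give
$$\Big\|\sum_P|u_P|\Big\|_q\lesssim\Lambda^CR^e.$$

Dilations preserve $(s,r)$. So, by (a), the reflected Fourier support of $u_P$ lies in
$$\{\tau\sim R,\ r\in4P,\ |s-g(r)|\lesssim h\}.$$
If the family has $O(1)$ pieces, we use the triangle inequality. Otherwise $h\sim k'\ell^2$. Normalize $J'$ to $[-1,1]$, subtract a tangent line of $g$ from $s$, and divide by $k'|J'|^2$. This is a linear change of $\xi$. After dilating by $R^{-1}$ we are in the setting of Lemma 6, with intervals of length $\sim\ell/|J'|\ge R^{-1}$.

Apply that lemma, and sum over the $O(\Lambda^C)$ families, cores and discarded pieces. For every $k$ we obtain
$$N_p(K_R^a)\lesssim_{a,k,\varepsilon}R^{C\varepsilon+(2/3)^k+(1-\theta^k)e},\qquad\theta=p/2\ge3/4.$$
Since $a$ and $\varepsilon$ are arbitrary, $e\le(2/3)^k+(1-\theta^k)e$. Therefore
$$e\le\Big(\frac2{3\theta}\Big)^k\le\Big(\frac89\Big)^k$$
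for all $k$. So $e=0$, and Proposition 7 is proved. ∎

## 6. Proof of Theorem 1

Stationary phase in $y$ and van der Corput's lemma in $x$ show that $\widehat{\mu^a}$ and its gradient are $O(|\xi|^{-1/2-1/n})$. Hence $N_2(K_R^a)\lesssim R^{-1/n}$. Now fix $p$ with $2m/(m+1)<p\le2$. Interpolation with Proposition 7 gives
$$N_p(K_R^a)\lesssim R^{-c}\quad\text{for some }c>0.\tag{21}$$

We pass to all $t>0$ by the argument of Nagel, Stein and Wainger [NSW]. Take $a\ge0$. Let $M^{(J)}$ be the maximal operator restricted to $2^{-J}\le t\le2^{J+1}$. Its $L^p$ norm $B_J$ is finite, by (8) and (21). For $|j|\le J$ put
$$T_{R,j}f=\sup_{2^j\le t\le2^{j+1}}|f*(K_R^a)_t|.$$
Then $T_{R,j}f\lesssim M^{(J)}(M_{\rm HL}f)$, where $M_{\rm HL}$ is the Hardy–Littlewood maximal operator.

It follows that $(f_j)\mapsto(T_{R,j}f_j)$ has norm $O(B_J)$ on $L^p(\ell^\infty)$. By (21) it has norm $O(R^{-c})$ on $L^p(\ell^p)$. Its norm on $L^p(\ell^2)$ is therefore $O(R^{-cp/2}B_J^{1-p/2})$.

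Apply this to the Littlewood–Paley pieces of $f$ at frequencies $\sim2^{-j}R$, and sum over $R$. The Schwartz term in (8) is controlled by $M_{\rm HL}$. We get $B_J\lesssim1+B_J^{1-p/2}$, so $\sup_JB_J<\infty$.

Thus $M$ is bounded on $L^p$. Exponents above $2$ follow by interpolation with $L^\infty$. Together with Section 2, this proves Theorem 1. ∎

## 7. Proof of Theorem 3

For $x\in\mathbb R^5$, $z\in\mathbb R$ and $y=(y_2,y_3,y_4)\in\mathbb R^3$, let
$$\phi(x,z,y)=(|x|^2-z^{38})^6+z^{228}+\sum_{i=2}^4(y_i-z^i)^{38}.$$
Let $S\subset\mathbb R^{10}$ be the graph of $1+\phi$ over a small neighbourhood of $0$. It is transversal. Take the density $a$ positive at the point over $0$. For $d>10$, add variables on which $\phi$ does not depend; the proof is unchanged.

**Condition (3) holds for every $p>2$.** Put $u_i=y_i-z^i$. In the coordinates $(x,z,u)$, the function $\phi$ is positive away from $0$ and weighted homogeneous of degree one. Its weights sum to
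$$\frac5{12}+\frac1{228}+\frac3{38}=\frac12.$$
So $\phi^{-1/p}$ is locally integrable for $p>2$. This handles the tangent hyperplane at $0$.

Next, $D^2\phi$ vanishes only at $0$. Indeed, $\partial_{y_i}^2\phi=0$ forces $u_i=0$. The Hessian of the weighted homogeneous polynomial $(|x|^2-z^{38})^6+z^{228}$ must then vanish. Applying Euler's identity twice shows that its gradient and its value vanish, so $x=z=0$.

Hence, for every other pair of a hyperplane $H$ and a point of $S\cap H$, the defining function of $H$ vanishes on $S$ to order at most two. Its absolute value to the power $-1/p$ is then locally integrable for $p>2$.

**The maximal operator is unbounded for some $p>2$.** For small $r>0$, let $\sum_{i=0}^4c_iz^i$ be the Taylor polynomial of degree four of $z^{228}$ at $z=r$. Then $|c_i|\lesssim r^{228-i}$. The function $l=c_0+c_1z+\sum_{i=2}^4c_iy_i$ is affine in the original variables, and
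$$\phi-l=(|x|^2-z^{38})^6+\Big(z^{228}-\sum_{i=0}^4c_iz^i\Big)+\sum_{i=2}^4(u_i^{38}-c_iu_i).$$
Put $\lambda=r^{230}$, and consider the set
$$|z-r|\le r^{7/5},\qquad\big||x|^2-z^{38}\big|\le\lambda^{1/6},\qquad|u_i|\le\lambda^{1/38}.$$
On it the middle term is $O(r^{223}r^7)$, and $|c_iu_i|\lesssim r^{224}r^6$. So $|\phi-l|\lesssim\lambda$ there.

The $x$-sections of this set are shells of radius $\sim r^{19}$ and relative thickness $\sim r^{1/3}$. Its measure is therefore $\sim r^b$, where
$$b=95+\frac13+\frac75+\frac{345}{19}<114.9.$$

Let $H_0$ be the hyperplane through the origin parallel to the graph of $l$. Let $f$ be the indicator of the $C\lambda$-neighbourhood of $H_0$ inside a fixed large ball. The graph of $1+l$ has distance $\sim1$ from the origin, so its dilates by $t\in[1,2]$ sweep out a set of measure $\sim1$ in that ball. Consequently $Mf\gtrsim r^b$ on a set of measure $\sim1$, while $\|f\|_p^p\sim r^{230}$.

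Letting $r\to0$, boundedness on $L^p$ forces $p\ge230/b>2$. ∎

## References

[BDIM1] S. Buschenhenke, S. Dendrinos, I. A. Ikromov, D. Müller, *Estimates for maximal functions associated to hypersurfaces in ℝ³ with height h<2: Part I*, arXiv:1704.06520.

[BDIM2] S. Buschenhenke, S. Dendrinos, I. A. Ikromov, D. Müller, *Lᵖ-estimates for FIO-cone multipliers*, arXiv:2511.05243.

[BIM] S. Buschenhenke, I. A. Ikromov, D. Müller, *Estimates for maximal functions associated to hypersurfaces in ℝ³ with height h<2: Part II. A geometric conjecture and its proof for generic 2-surfaces*, arXiv:2209.07352.

[BLMW] S. Buschenhenke, W. Li, D. Müller, H. Wang, *Lᵖ-estimates for maximal averages along mixed homogeneous hypersurfaces in ℝ³*, arXiv:2608.22012.

[GOS] S. Gan, C. Oh, J. Shin, *Sharp helical maximal estimates in all dimensions*, arXiv:2610.37250.

[Gr] A. Greenleaf, *Principal curvature and harmonic analysis*, Indiana Univ. Math. J. 30 (1981).

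[GWZ] L. Guth, H. Wang, R. Zhang, *A sharp square function estimate for the cone in ℝ³*, Ann. of Math. 192 (2020).

[IKM] I. A. Ikromov, M. Kempe, D. Müller, *Estimates for maximal functions associated with hypersurfaces in ℝ³ and related problems of harmonic analysis*, Acta Math. 204 (2010).

[IS] A. Iosevich, E. Sawyer, *Maximal averages over surfaces*, Adv. Math. 132 (1997).

[Li] J. Li, *L² affine Fourier restriction theorems for smooth surfaces in ℝ³*, arXiv preprint, October 2022.

[LY] J. Li, T. Yang, *Decoupling for smooth surfaces in ℝ³*, arXiv preprint, 2021.

[NSW] A. Nagel, E. M. Stein, S. Wainger, *Differentiation in lacunary directions*, Proc. Nat. Acad. Sci. USA 75 (1978).

[PS] M. Pramanik, A. Seeger, *Lᵖ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).

[St] E. M. Stein, *Maximal functions: spherical means*, Proc. Nat. Acad. Sci. USA 73 (1976).
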